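\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\Q}{\mathcal Q}
\newcommand{\R}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\T}{\mathcal T}
\newcommand{\U}{\mathcal U}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tRe}{\operatorname{Re}}
\newcommand{\tIm}{\operatorname{Im}}
\newcommand{\bfrac}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\modd}[1]{\;(\textup{mod}\;#1)}

\begin{document}
\title{Prime values of $a^2+p^4$ with $p$ small}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the asymptotic formula of Heath-Brown and Li for primes
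$a^2+p^4\le x$ remains true when the range of the prime $p$ is cut down from
$x^{1/4}$ to $x^{1/6}$, and that a lower bound of the expected order holds down
to $x^{1/14}$. In particular there are infinitely many primes $a^2+p^4$ with
$p<a^{1/7}$. The proof includes a result on the Jacobi--Kubota symbol in almost
all narrow sectors.
\end{abstract}

\maketitle

\section{Introduction}

A polynomial is expected to take infinitely many prime values unless there is
an obvious reason for it not to. This is open even for $a^2+1$, and one
measure of progress is the thinness of the sequences in two variables that can
be handled. We say that a sequence has exponential density $\theta$ if it has
$x^{\theta+o(1)}$ members up to $x$. Thus $a^2+b^2$ has density $1$, and
$a^2+1$ has density $1/2$.

Friedlander and Iwaniec \cite{FI} counted the primes $a^2+b^4$, where the
density is $3/4$, and Heath-Brown \cite{HB} counted the primes $a^3+2b^3$,
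where it is $2/3$. Heath-Brown and Li \cite{HBL} then showed that in the first
of these results $b$ may be taken to be a prime $p$. Related sequences have
since been treated by Maynard \cite{May}, Xiao \cite{Xiao}, Merikoski
\cite{Mer1,Mer2}, and Green and Sawhney \cite{GS}. In \cite{Mer2}, for example,
there is an asymptotic formula for primes $a^2+b^2\le x$ with $b$ in any set of
$x^{2/5+\epsilon}$ primes of size about $\sqrt x$.

Densities below $2/3$ have been reached by making one variable small and asking
only for a lower bound. Li \cite{Li} did this for $a^3+2b^3$, with density
$43/67+\epsilon$, and Harman and Lewis \cite{HL} did it for $a^2+b^2$, with
density $0.619$. Here we make the prime variable in $a^2+p^4$ small. Put
\[
\Pi(x,Y)=\#\{(a,p):\ a\ge1,\ p\le Y,\ a^2+p^4\le x,\ a^2+p^4\text{ is prime}\}
\]
and
\[
\Pi_0(x,Y)=\frac{\nu}{\log x\log Y}\int_0^Y\sqrt{x-y^4}\,dy,\qquad
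\nu=\prod_p\left(1-\frac{\chi_4(p)}{p-1}\right),
\]
where $\chi_4$ is the non-principal character modulo $4$.

\begin{thm}\label{thm:1}
As $x\to\infty$ we have $\Pi(x,Y)\sim\Pi_0(x,Y)$, uniformly for
$x^{1/6}\le Y\le x^{1/4}$. If $x^{1/6+\epsilon}\le Y\le x^{1/4}$ then
\[
\Pi(x,Y)=\Pi_0(x,Y)\left(1+O_\epsilon\bfrac{\log\log x}{\log x}\right).
\]
\end{thm}

\begin{thm}\label{thm:2}
If $x$ is large and $x^{1/14}\le Y\le x^{1/4}$ then
$\Pi(x,Y)\ge\frac1{100}\Pi_0(x,Y)$. Moreover there are infinitely many primes
$a^2+p^4$ with $p<a^{1/7}$.
\end{thm}

The theorem of Heath-Brown and Li is the case $Y=x^{1/4}$ of Theorem
\ref{thm:1}, with the relative error $O((\log x)^{-1+\epsilon})$. At the lower
ends of our two ranges the densities are $2/3$ and $4/7=0.571\ldots$

\begin{rem}
One expects the asymptotic formula for all $Y\ge x^\epsilon$, and we do not
prove this. It would give primes $a^2+b^2\le x$ with $b\le x^{2\epsilon}$. Our
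argument ceases to give an asymptotic formula below $x^{1/6}$ because it then
says nothing about products of three primes of size about $x^{1/3}$. The
exponent $1/14$ comes from a numerical computation.
\end{rem}

We need a level of distribution and a bound for bilinear sums, and the second
is the main task. The Gaussian integers $p^2+ia$ lie in a sector of angle about
$1/T$, where $T\asymp\sqrt x/Y^2$. The bilinear form therefore breaks into
about $T$ blocks which do not interact. After a unimodular change of basis
almost every block resembles the form treated in \cite{FI} and \cite{HBL}, and
we use two of the main tools of those papers on it (Lemmas \ref{lem:HBL} and
\ref{lem:FI} below).

Each block, however, has its own main terms. To control them we must know that
the coefficients are equidistributed in almost all sectors of angle $1/T$, and
that they do not correlate there with the Jacobi--Kubota symbol. We prove this
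for any coefficients having a prime variable whose cofactor is a little longer
than $T$ (Proposition \ref{prop:sectors}). We also show that it is enough to
have this information for \emph{either} of the two sets of coefficients
(Proposition \ref{prop:bilinear}), although Cauchy's inequality removes the
longer one. This is essential for Theorem \ref{thm:2}.

We now define the sequences to be compared. A Gaussian integer is primary if it
is $1$ modulo $2+2i$, and primitive if no rational prime divides it. We write
$N(z)=|z|^2$, and $\varpi$ always denotes a primary prime. Unless we say
otherwise, Gaussian variables of summation and divisors are primary. Let
\[
x^{1/15}\le Y\le x^{1/4},\quad J=(Y,2Y],\quad X=Y\sqrt x,\quad L=\log x,\quad
P_0=\exp(L^{3/4}).
\]
Put $\lambda(m)=\log p$ if $m=p^2$ with $p\in J$, and $\lambda(m)=0$ otherwise.
Let
\[
G(t)=\int_J\sqrt{\max(t-y^4,0)}\,dy .
\]
On $[x/2,x]$ the derivative $G'$ is a difference of two decreasing functions of
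size $O(X/x)$, as one sees on substituting $y=t^{1/4}u$. Let $\R$ be the set of
primary $z$ for which $N(z)$ has no prime factor below $P_0$. We define
$\A=\{a(\zeta)\}$ and $\B=\{b(\zeta)\}$ by
\[
a(\zeta)=\lambda(|\tRe\zeta|),\qquad b(\zeta)=2\nu G'(N(\zeta))
\]
if $\zeta\in\R$ is primitive and $x/2<N(\zeta)\le x$, and by
$a(\zeta)=b(\zeta)=0$ otherwise. Finally put $\E(\zeta)=a(\zeta)-b(\zeta)$,
$\pi(\A)=\sum_\varpi a(\varpi)$ and $\pi(\B)=\sum_\varpi b(\varpi)$. Both
theorems will follow from the next result.

\begin{prop}\label{prop:main}
\begin{enumerate}
\item[(i)] If $Y\ge x^{1/6+\epsilon}$ then $\pi(\A)-\pi(\B)\ll XL^{-2}\log L$.
\item[(ii)] If $Y\ge x^{1/6}L^{-5}$ then $\pi(\A)-\pi(\B)=o(X/L)$.
\item[(iii)] If $Y\ge x^{1/14}L^{-5}$ then $\pi(\A)\ge0.014\,\pi(\B)+o(X/L)$.
\end{enumerate}
\end{prop}

Throughout, $\eta\in(0,1/100]$ is fixed, $\epsilon>0$ is arbitrarily small, and
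$A,B,C$ are large constants. Implied constants may depend on all of these, and
are ineffective. The letter $I$ denotes an interval, and $e(t)=e^{2\pi it}$.

\section{Setting up the sieve}

We first deduce the theorems. Apply Proposition \ref{prop:main} with $(x,Y)$
replaced by $(2^{-i}x,2^{-j}Y)$, where $i\ge0$, $j\ge1$ and $2^i,2^j\le L^4$,
ignoring the empty cases in which $(2^{-j}Y)^4>2^{-i}x$. The ranges left out
contribute $O(X/L^3)$ to both $\Pi$ and $\Pi_0$, while $\Pi_0\asymp X/L^2$. Each
prime $a^2+p^4$ gives two primary primes, and the Prime Ideal Theorem shows that
\[
\pi(\B)=2\nu\,(G(x)-G(x/2))/L+O(X/L^2).
\]
The estimates for $\Pi(x,Y)$ follow on summing over $i$ and $j$. For the last
claim of Theorem \ref{thm:2}, take $Y=x^{1/14}/4$ in (iii).

Our arithmetic information consists of two propositions.

\begin{prop}\label{prop:level}
For any $A$ we have
\[
\sum_{N(w)\le Xx^{-\eta}}\ \sup_I\Big|\sum_{w\mid\zeta,\ N(\zeta)\in I}
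\E(\zeta)\Big|\ll XL^{-A}.
\]
\end{prop}

Given $\eta$ and $C$, call a pair $(u,v)$ \emph{admissible} if
\[
\frac{x^{1/2+\eta}}{Y}\le N(u)\le x^{1/2-\eta}Y,\qquad
N(u)\notin[\sqrt xL^{-C},\sqrt xL^{C}],\qquad N(v)\ge\frac{x^{1/2+\eta}}{Y^2}.
\]

\begin{prop}\label{prop:tri}
Let $C$ be large enough in terms of $\eta$ and $A$. Then
\[
\sum_{(u,v)\textup{ admissible}}\alpha(u)\beta(v)\sum_{N(\varpi)\in I}
N(\varpi)^{it}\,\E(u\varpi v)\ll XL^{-A},
\]
uniformly for $|\alpha|,|\beta|\le1$, for $|t|\le x^{11}$, and in $I$.
\end{prop}

In the rest of this section we derive Proposition \ref{prop:main} from these.
The method is Harman's \cite{Har}, expressed through weights in the manner of
Ford and Maynard \cite{FM}. Variables will be separated as follows.

\begin{lem}\label{lem:sep}
There is a function $\kappa\ge0$ supported on $|t|\le x^{10}$, with
$\int\kappa\ll L$, such that for each $I$ there is a function $\kappa_I$ with
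$|\kappa_I|\le\kappa$ and
\[
1_I(y)=\int\kappa_I(t)y^{it}\,dt+O(x^{-4})
\]
whenever $y$ is a quotient of positive integers not exceeding $x^3$.
\end{lem}

\begin{proof}
The numbers $\log y$ are $O(L)$ and are spaced $\gg x^{-6}$ apart. We may
therefore suppose that the logarithms of the endpoints of $I$ are $O(L)$ and at
distance $\gg x^{-6}$ from all of them. Truncated Fourier inversion gives the
result, with $\kappa(t)\asymp\min(L,1/|t|)$.
\end{proof}

Let $\N$ be the set of primary $z$ all of whose prime factors have norm at
least $x^{1/100}$, and let $D=x^{0.54}$.

\begin{lem}\label{lem:fund}
If $W(\zeta)=\sum_{w\mid\zeta,\,N(w)\le D}\theta(w)$ with $\theta(w)\ll1$, then
$\sum_{\zeta\in\N}\E(\zeta)W(\zeta)\ll XL^{-A}$.
\end{lem}

\begin{proof}
Let $\zeta$ be primitive, and let $w\in\N$ be a divisor with $N(w)\le D$. Let
$d$ run over divisors of $\zeta$ whose prime factors have norm below
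$x^{1/100}$. If $\zeta\notin\N$ we pair $d$ with $d\varpi$, where $\varpi$ is
the prime factor of $\zeta$ of least norm. This gives
\[
1_\N(\zeta)=\sum_{N(wd)\le D}\mu(d)-\sum_{\zeta=wd\varpi v}\mu(d),
\]
where the last sum is subject to $N(\varpi)<x^{1/100}$, $N(wd)\le D$ and
\begin{equation}\label{eq:cross}
N(wd\varpi)>D,\qquad P^-(d)>N(\varpi),\qquad P^-(v)\ge N(\varpi).
\end{equation}
Here $P^-$ is the least norm of a prime factor, and $P^-(1)=x$. Note that
$u=wd$ determines $w$ and $d$. Proposition \ref{prop:level} handles the first
sum. In the second we have $x^{0.53}<N(u)\le x^{0.54}$ and
$N(v)\ge x^{0.45}/2$, so $(u,v)$ is admissible with $\eta=1/100$. We keep these
restrictions, remove \eqref{eq:cross} by Lemma \ref{lem:sep}, and apply
Proposition \ref{prop:tri}.
\end{proof}

\begin{lem}\label{lem:upper}
Let $x^{1/4}\le U\le V/2\le D/2$. The sum of $a(\zeta)+b(\zeta)$ over those
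$\zeta\in\N$ having a divisor with norm in $[U,V]$ is $O(XL^{-2}\log(V/U))$.
The sum over those $\zeta\in\N$ which are not square-free is
$O(XL^{-2}\log L)$. The implied constants are absolute.
\end{lem}

\begin{proof}
For $x^{1/4}\le t\le x$ the set $\N$ has $O(t/L)$ elements of norm at most $t$.
Hence the first bound holds for $b(\zeta)$, even if $\zeta$ is counted once for
each such divisor. Lemma \ref{lem:fund} transfers it to $a(\zeta)$. If
$\varpi^2\mid\zeta$ with $N(\varpi)>\sqrt xL^{-3}$ we use the first bound. Any
other $\varpi$ contributes $O(Y(\sqrt xN(\varpi)^{-2}+1))$, and the total of
these is $O(XL^{-3})$.
\end{proof}

If $\zeta\in\N$ is primitive and square-free, with $x/2<N(\zeta)\le x$, we write
\[
\zeta=\varpi_1\cdots\varpi_k,\qquad N(\varpi_i)=x^{\xi_i/14},\qquad
\xi_1>\dots>\xi_k,\qquad\xi_\I=\sum_{i\in\I}\xi_i .
\]
Thus $k\le100$, and $14-O(1/L)\le\sum\xi_i\le14$. We call such a $\zeta$
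\emph{good} if $\zeta=u\varpi v$ for some admissible pair $(u,v)$.

\begin{lem}\label{lem:good}
Let $W(\zeta)$ be bounded. Suppose that it depends only on $k$ and on the truth
of $O(1)$ inequalities $\sum m_i\xi_i\le t$, with integers $|m_i|\le2$. If $C$
is large enough then $\sum_{\zeta\textup{ good}}\E(\zeta)W(\zeta)\ll XL^{-3}$.
\end{lem}

\begin{proof}
Admissibility and the ordering of the $\xi_i$ are also expressed by such
inequalities. We may therefore split the sum into $O(1)$ parts, on each of
which $k$ and $W$ are constant and a fixed grouping of the $\varpi_i$ gives an
admissible pair. We keep the conditions of admissibility, remove the others by
Lemma \ref{lem:sep}, and apply Proposition \ref{prop:tri}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}, parts (i) and (ii)]
Take $W(\zeta)=\sum_{w\mid\zeta,\,N(w)\le\sqrt x}\mu(w)$, which is $1$ on
primes. Call $\zeta\in\N$ exceptional if it is not square-free, or if it has a
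divisor with norm in
\[
[\sqrt xL^{-C},\sqrt xL^C]\cup[x^{1/3}/2,\ x^{1/2+\eta}/Y].
\]
Suppose that $\zeta$ is composite and not exceptional, and that
$W(\zeta)\ne0$. Pairing $w$ with $w\varpi_k$, we find that $\zeta=u\varpi_kv$
with $N(u)\le\sqrt x<N(u\varpi_k)$. Then $N(v)<\sqrt x<2N(v\varpi_k)$. Since
$N(\varpi_k)<\sqrt xL^{-C}$, neither $u$ nor $v$ is $1$, so both have norm
above $N(\varpi_k)$. Hence both norms exceed $x^{1/4}/2$, and the larger
exceeds $x^{1/3}/2$. It follows that $\zeta$ is good.

By Lemmas \ref{lem:fund} and \ref{lem:good} it remains to bound the
contribution of exceptional $\zeta$, for which we use Lemma \ref{lem:upper}. In
case (i) we take $\eta\le\epsilon/2$, so that the second interval is empty, and
obtain $O(XL^{-2}\log L)$. In case (ii) we obtain $O(\eta X/L)$ for large $x$,
with an absolute constant, and $\eta$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}, part (iii)]
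Now call $\zeta\in\N$ exceptional if it is not square-free, or if some $\xi_\I$
is within $20\eta$ of one of $5,6,7,8,9$. By Lemma \ref{lem:upper}, applied to
the complementary divisor where necessary, such $\zeta$ have total weight
$O(\eta X/L)$. Call $\zeta$ \emph{bad} if it is composite and neither good nor
exceptional. For bad $\zeta$ the margin $20\eta$ allows us to argue as though
$\sum\xi_i=14$, and we have the following property.
\begin{equation}\label{eq:bad}
\text{If $\I\cap\K=\emptyset$, $6<\xi_\I<8$ and $\xi_\K>5$, then
$\I\cup\K=\{1,\dots,k\}$.}
\end{equation}

For a set of indices $\U$ put
\[
S_\U=\sum_{\I\supseteq\U,\ \xi_\I\le7}(-1)^{|\I\setminus\U|},\qquad
S=S_\emptyset .
\]
If $\zeta$ is bad and $\xi_j<2$ for some $j\notin\U$, then $S_\U=0$. Otherwise
there would be a set $\I$ not containing $j$ with $\xi_\I<7<\xi_\I+\xi_j$. Both
$\I$ and the complement of $\I\cup\{j\}$ would have sums in $(5,7)$, and one of
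these sums would exceed $6$. This contradicts \eqref{eq:bad}.

Replacing $\I$ by its complement shows that $S=0$ when $k$ is even. Thus a bad
$\zeta$ with $S\ne0$ has $\xi_k\ge2$, and $k=3$ or $5$. If $k=3$ then $\xi_1<7$
and $S=-2$, and \eqref{eq:bad} gives $\xi_1<6$ or $\xi_2<5$. If $k=5$ then
$S=6-2m$, where $m$ is the number of pairs with sum above $7$. Any two such
pairs meet. Hence $m\le4$, and $m=4$ implies $\xi_2+\xi_3+\xi_4<7$. Moreover
\eqref{eq:bad} gives
\begin{equation}\label{eq:five}
\xi_1+\xi_2<6\qquad\text{or}\qquad\xi_3+\xi_4<5 .
\end{equation}

To offset the positive values of $S$ we use the sets
\begin{align*}
\Q&=\{(t_1,t_2):\ t_2\le t_1,\ t_1+t_2\le6,\ t_1+2t_2\ge8,\ 2t_2-t_1\ge2\},\\
\T&=\{(t_1,t_2,t_3):\ 2\le t_3\le t_2\le t_1,\ t_1+t_2\le5\},
\end{align*}
and we take
\[
W=S-\sum_{i<j,\ (\xi_i,\xi_j)\in\Q}S_{\{i,j\}}
-6\,\#\{i<j<l:\ (\xi_i,\xi_j,\xi_l)\in\T\}.
\]
On $\T$ we have $6\le t_1+t_2+t_3\le7.5<14\times0.54$, so on square-free
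$\zeta$ the weight $W$ has the form required in Lemma \ref{lem:fund}. It equals
$1$ on primes.

On $\Q$ we have $t_1+t_2\ge16/3$. For bad $\zeta$, each $S_{\{i,j\}}$ above is
therefore $1$ if all the other $\xi_l$ are at least $2$, and is $0$ otherwise.
In the first case of \eqref{eq:five} all six pairs with $i<j\le4$ lie in $\Q$,
because
\[
\xi_i+2\xi_j\ge\xi_3+\xi_4+\xi_5>8,\qquad
2\xi_j-\xi_i\ge\xi_4+\xi_5-\xi_1>8-\xi_3-\xi_1>2.
\]
In the second case $(\xi_3,\xi_4,\xi_5)\in\T$. Thus $W\le0$ for all bad
$\zeta$. Since $a(\zeta)\ge0$, Lemmas \ref{lem:fund} and \ref{lem:good} yield
\[
\pi(\A)\ge\pi(\B)-\sum_{\zeta\text{ bad}}b(\zeta)|W(\zeta)|+O(\eta X/L).
\]

If a bad $\zeta$ has a triple in $\T$ with sum $s$, then \eqref{eq:bad} shows
that all the other $\xi_l$ exceed $9-s$. By the Prime Ideal Theorem, the sum
over bad $\zeta$ is therefore at most
\[
(2I_1+2I_2+2I_3+I_4+6I_5)\,\pi(\B)+o(X/L),
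\]
where the constants $I_j$ are as follows. The case $k=3$ gives
\begin{align*}
I_1&=\int_{14/3}^6\frac{14}{s(14-s)}\log\frac{s}{14-2s}\,ds
\le\tfrac34\log\tfrac32\,\big(6\log6-7\log\tfrac{14}3+\log2\big)<0.2009,\\
I_2&=\int_6^7\frac{14}{s(14-s)}\log\frac5{9-s}\,ds
\le\log\tfrac43\,\big(1+\log\tfrac{20}{27}\big)<0.2014.
\end{align*}
Here we used Chebyshev's inequality for the product of a decreasing and an
increasing function. In the case $k=5$, $m=4$, the point $(\xi_2,\dots,\xi_5)$
lies in a simplex of volume $1/432$, and the density $14/(\xi_1\cdots\xi_5)$ is
at most $14/96$. Hence $2I_3<0.0007$.

The remaining terms involve Buchstab's function $\omega$, which is less than
$0.57$ on $[2,\infty)$. The quadrilateral $\Q$ has vertices
$(\frac83,\frac83)$, $(3,3)$, $(\frac{10}3,\frac83)$, $(3,\frac52)$ and area
$\frac16$, so that
\[
I_4=\int_\Q\frac{7}{t_1t_2}\,\omega\bfrac{14-t_1-t_2}{2}dt_1dt_2
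\le\frac16\cdot\frac9{64}\cdot7\cdot0.57<0.0936.
\]
The simplex $\T$ has vertices $(2,2,2)$, $(3,2,2)$, $(\frac52,\frac52,2)$,
$(\frac52,\frac52,\frac52)$ and volume $\frac1{24}$. With $s=t_1+t_2+t_3$, the
log-concave function $t_1t_2t_3(9-s)$ exceeds $23$ at each vertex. Thus
\[
6I_5=6\int_\T\frac{14}{t_1t_2t_3(9-s)}\,\omega\bfrac{14-s}{9-s}dt_1dt_2dt_3
\le\frac{6\cdot14\cdot0.57}{24\cdot23}<0.0868.
\]
The total is less than $0.986$, and (iii) follows since $\eta$ is arbitrary.
\end{proof}

Proposition \ref{prop:level} is proved in Sections \ref{sec:level} and
\ref{sec:fl}. The remaining sections are devoted to Proposition \ref{prop:tri}.

\section{Level of distribution}\label{sec:level}

We follow Fouvry and Iwaniec \cite{FouI}, and use their large sieve inequality
(see also \cite[Lemma 3.2]{FI})
\begin{equation}\label{eq:ls}
\sum_{d\le D}\ \sum_{\rho^2+1\equiv0\modd d}
\Big|\sum_{m\le M}\gamma_me(\rho m/d)\Big|^2\ll(D+M)\sum_m|\gamma_m|^2,
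\end{equation}
valid for all $D,M\ge1$. Some extra uniformity will be needed in Section
\ref{sec:long}. In this section $w$ and $z$ need not be primary. For a convex
subset $\Omega$ of the disc $|\zeta|\le2\sqrt x$ put
\[
r(w;q,z_0,\Omega)=\sum_{\substack{z\equiv z_0\modd q\\ wz\in\Omega}}
\lambda(\tRe wz)-\frac1{qN(w)}\sum_{b\equiv\tRe wz_0\modd q}\lambda(b)
\int1_\Omega(b+ia)\,da .
\]

\begin{lem}\label{lem:level}
Let $r(w)$ be the supremum of $|r(w;q,z_0,\Omega)|$ over $q\le x^{\eta/100}$
and all $z_0$ and $\Omega$. The sum of $r(w)$ over primitive $w$ of odd norm at
most $Xx^{-\eta}$ is $O(Xx^{-\eta/100})$.
\end{lem}

\begin{proof}
Let $R=\lceil x^{\eta/50}\rceil$. Divide $(Y^2,4Y^2]$ into $R$ equal intervals
$I$. Take a smooth partition of unity on $|a|\le2\sqrt x$, consisting of $O(R)$
non-negative functions $F$ on the scale $\sqrt x/R$. We can bound
$1_\Omega(b+ia)$ above and below by sums of the products $1_I(b)F(a)$. By
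convexity the two sums differ in only $O(R)$ terms, so their main terms differ
by $O(XL/(RN(w)))$. This is acceptable, and it remains to consider each product
separately.

Let $d=N(w)$, and choose $\rho\in[0,d)$ with $w\mid1+i\rho$. Then
$\rho^2+1\equiv0\modd d$, and $(d,\rho)$ determines $w$ up to a unit. The
relation $wz=b+i(\rho b+dt)$ gives an isomorphism $z\mapsto(b,t)$ from $\Z[i]$
to $\Z^2$. The condition on $z$ becomes $(b,t)\equiv(b_0,t_0)\modd q$. By
Poisson summation in $t$, the remainder is
\[
\sum_{b\in I,\ b\equiv b_0\modd q}\lambda(b)\sum_{h\ne0}
e\left(\frac{h\rho b}{qd}+\frac{ht_0}q\right)\int F(qdu)e(-hu)\,du .
\]

For $D_1<d\le2D_1$ the terms with $|h|>H_0=qD_1R^2/\sqrt x$ are negligible, and
the integral is over $u\ll\sqrt x/(qD_1)$. Fix $u$, the sign of $h$, and the
class of $h$ modulo $q$. Then $hb=qm+m_0$ with $m_0$ fixed and
$m\ll H_0Y^2\le qR^2D_1$. The resulting coefficients satisfy
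$\sum|\gamma_m|^2\ll x^\epsilon H_0Y$. By Cauchy's inequality and
\eqref{eq:ls}, the sum over $d$ and $\rho$ of the absolute value of the
remainder is
\[
\ll\frac{\sqrt x}{D_1}\big(D_1\cdot qR^2D_1\cdot x^\epsilon H_0Y\big)^{1/2}
\ll qR^2x^\epsilon(D_1X)^{1/2}\ll qR^2Xx^{\epsilon-\eta/2}.
\]
We can afford to sum this over all $I$, $F$, $q$, $b_0$, $t_0$ and dyadic
$D_1$.
\end{proof}

\section{Application of the Fundamental Lemma}\label{sec:fl}

We first note that imprimitive elements are harmless. If $\zeta$ is imprimitive
and $|\tRe\zeta|=p^2$, then $p\mid\tIm\zeta$. An imprimitive $\zeta\in\R$ is
divisible by a rational prime $\ell\ge P_0$. Hence, for $t\le4x$,
\begin{equation}\label{eq:imp}
\sum_{\substack{N(\zeta)\le4x\\ \zeta\text{ imprimitive}}}
\lambda(|\tRe\zeta|)\tau(\zeta)^2\ll x^{1/2+\epsilon},\qquad
\sum_{\substack{\zeta\in\R,\ N(\zeta)\le t\\ \zeta\text{ imprimitive}}}
\tau(\zeta)^2\ll\frac{tL^3}{P_0}.
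\end{equation}

In Proposition \ref{prop:level} we may thus take $w\in\R$ to be primitive, and
drop the primitivity of $\zeta$. Let $I=(t_1,t_2]\subseteq(x/2,x]$. We sift
$N(\zeta)$ by the odd primes $\ell<P_0$. The Fundamental Lemma
\cite[Chapter 6]{FIO}, with level $x^{\eta/2}=P_0^s$, gives the expected main
term with relative error $O(e^{-s})$, together with the sum of the remainders
up to that level. Here $s\gg L^{1/4}$.

Let $d$ be a product of distinct sifting primes. If $|\tRe\zeta|=p^2$, then
$d\mid N(\zeta)$ exactly when $\zeta$ has a primitive divisor $\delta$ of norm
$d$, and $\delta$ is unique. We apply Lemma \ref{lem:level} to $w\delta$, with
$q=2$, $z_0=1$ and $\eta/2$ in place of $\eta$. Note that $w\delta$ determines
$w$ and $\delta$. With the Prime Number Theorem, this shows that the sum of
$a(\zeta)$ is, up to an acceptable error,
\[
V_\A\frac{G(t_2)-G(t_1)}{N(w)},\qquad
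V_\A=\prod_{2<\ell<P_0}\left(1-\frac{1+\chi_4(\ell)}\ell\right).
\]

For $\B$ we count lattice points $\zeta/w$ in residue classes, in discs of area
$\gg x^{1/4}$. There are about $\pi t/8$ primary elements of norm at most $t$.
Partial summation gives the main term
\[
\frac{\pi\nu}4V_\B\frac{G(t_2)-G(t_1)}{N(w)},\qquad
V_\B=\prod_{2<\ell<P_0}\left(1-\frac1\ell\right)
\left(1-\frac{\chi_4(\ell)}\ell\right).
\]
The factors of $V_\A/V_\B$ are $1+O(\ell^{-2})$, and the complete product is
$\nu L(1,\chi_4)=\pi\nu/4$. The two main terms therefore differ by
$O(X/(P_0N(w)))$. This proves Proposition \ref{prop:level}.

\section{Reduction of Proposition \ref{prop:tri} to a bilinear form bound}

For $z=r+is$ with $r$ odd and $s$ even, and for primitive primary $w$, the
Jacobi--Kubota symbol and the Dirichlet symbol are
\[
[z]=i^{(r-1)/2}\bfrac{s}{|r|},\qquad\bfrac zw=\bfrac{\tRe wz}{N(w)}.
\]
When $w$ is prime the second of these is the quadratic character modulo
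$\bar w$. By \cite[Lemma 20.1]{FI},
\begin{equation}\label{eq:mult}
[wz]=\pm[w][z]\bfrac zw,
\end{equation}
where the sign depends only on the quadrants containing $w$, $z$ and $wz$.

Let $T=4\lceil\sqrt x/Y^2\rceil$, and divide the plane into the sectors
\[
S_k=\{z:\ 2\pi k/T\le\arg z<2\pi(k+1)/T\}\qquad(0\le k<T).
\]
Each lies in a quadrant. A \emph{box} is a set
$\{z:\arg z\in I',\ N(z)\in I\}$. A \emph{$K$-sequence} is a function supported
on primitive primary $z$ with $K<N(z)\le2K$. The arguments of such $z$ are
spaced $\gg1/K$ apart. For a $K$-sequence $\gamma$ we put
\[
\sigma_k(\gamma)=\sup\Big|\sum_{z\in U,\ z\equiv z_0\modd q}\gamma(z)[z]^j\Big|,
\qquad\|\gamma\|_Q=\frac1K\sum_k\sigma_k(\gamma).
\]
The supremum is over boxes $U\subseteq S_k$, moduli $q\le Q$ divisible by $4$,
classes $z_0$, and $j\in\{0,1\}$. Restricting $N(z)$ to an interval does not
increase $\|\gamma\|_Q$.

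For either choice of sign let
\[
\cS(\alpha,\beta)=\sum_{w,z}\alpha(w)\beta(z)\lambda(\pm\tRe wz).
\]

\begin{prop}\label{prop:bilinear}
Let $C$ be large enough in terms of $\eta$ and $A$, and let $Q=L^C$. Let
$\alpha$ be an $M$-sequence and $\beta$ an $N$-sequence, both bounded by $1$,
where
\[
x/8\le MN\le x,\qquad x^{1/2+\eta}/Y\le N\le\sqrt xL^{-C}.
\]
Then
\begin{align}
\cS(\alpha,\beta)&\ll X\big(L^{-A}+L^C\|\beta\|_Q^{1/2}\big),\label{eq:short}\\
\cS(\alpha,\beta)&\ll X\big(L^{-A}+L^C\|\alpha\|_Q^{1/4}\big).\label{eq:long}
\end{align}
\end{prop}

We call a $K$-sequence \emph{factorable} if, for primitive $z$ with
$K<N(z)\le2K$, it is given by
\begin{equation}\label{eq:fact}
\gamma(z)=\sum_{\varpi v=z,\ N(\varpi)\in I}N(\varpi)^{it}\beta(v).
\end{equation}
Here $\varpi$ and $v$ are primitive elements of $\R$, we have $|t|\le x^{11}$
and $|\beta|\le1$, and $\beta$ is supported on $N(v)\ge Tx^{\eta/2}$.

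\begin{prop}\label{prop:sectors}
Let $K\le x$ and $\gamma(z)=\sum_i\theta_i\gamma_i(z)1_{I_i}(N(z))$, where the
$\gamma_i$ are factorable $K$-sequences and $\sum|\theta_i|\le L^A$. Then for
$Q\le L^A$ we have
\[
\|\gamma\|_Q\le\frac1K\sup_I\Big|\sum_{N(z)\in I}\gamma(z)\Big|+O(L^{-A}).
\]
\end{prop}

\begin{proof}[Deduction of Proposition \ref{prop:tri}]
After a dyadic division it suffices to bound $\sum\alpha(u)\gamma(z)\E(uz)$,
where $\alpha$ is a $K'$-sequence supported on $\R$ and $\gamma$ is a factorable
$K$-sequence. Here $x/8\le KK'\le x$, and $N=\min(K,K')$ satisfies
$x^{1/2+\eta/2}/Y\le N\ll\sqrt xL^{-C}$.

For primitive $z\in\R$ with $K<N(z)\le2K$, let $\gamma_0(z)$ be the number of
prime factors of $z$ with norm in $(P_0,2P_0]$. This sequence is factorable.
Divide $(K,2K]$ into $\lceil L^B\rceil$ equal intervals $I_i$. By considering
products of two primes we see that $\sum_{N(z)\in I_i}\gamma_0(z)\gg|I_i|L^{-2}$.
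Since $\gamma,\gamma_0\ll L$, there are $\theta_i\ll L^3$ such that
\[
\gamma^\flat(z)=\gamma(z)-\sum_i\theta_i\gamma_0(z)1_{I_i}(N(z))
\]
has sum zero over each range $N(z)\in I_i$. Then $\gamma^\flat\ll L^4$, and its
sum over any range $N(z)\in I$ is $O(KL^{4-B})$. Proposition
\ref{prop:sectors} gives
\begin{equation}\label{eq:flat}
\|\gamma^\flat\|_Q\ll L^{4-B}
\end{equation}
whenever $Q$ is a fixed power of $L$.

The contribution of $\gamma-\gamma^\flat$ is $O(XL^{-A})$ for any fixed $B$.
This follows from Proposition \ref{prop:level} with $w=u\varpi$, since
$N(w)\le2P_0Xx^{-\eta}$. In the contribution of $\gamma^\flat$ we drop the
primitivity of $uz$, by \eqref{eq:imp}. The part involving $b(uz)$ is then
$O(XL^{4-B})$, by partial summation.

In the part involving $a(uz)$ we must remove the condition $x/2<N(uz)\le x$.
Divide the ranges of $N(u)$ and $N(z)$ into $R=\lceil L^{2A+8}\rceil$ equal
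intervals. If a pair of intervals does not decide the condition, then $N(uz)$
is within $O(x/R)$ of $x/2$ or $x$. For given $p$ this confines $\tIm uz$ to
$O(1)$ intervals of length $O(\sqrt{x/R})$. The shorter variable also confines
it to $O(1)$ residue classes to a modulus exceeding $N$. Such pairs therefore
contribute $O(L^4Y(\sqrt{x/R}+N))$, which is $O(XL^{-A})$.

To each remaining pair we apply Proposition \ref{prop:bilinear}, with $\eta/2$
and $5A+20$ in place of $\eta$ and $A$. This fixes $C$ and $Q$. We use
\eqref{eq:short} if $K<K'$, and \eqref{eq:long} otherwise. By \eqref{eq:flat}
the total is $O(XL^{-A})$ once $B$ is large enough.
\end{proof}

\section{The bilinear form over Gaussian integers}\label{sec:disp}

We now begin the proof of \eqref{eq:short}. Put $n=N/T$ and $H=\sqrt{M/N}$, so
that
\[
Yx^\eta\ll n\ll Y^2L^{-C},\qquad Hn\asymp Y^2,\qquad HNY\asymp X.
\]
Each sector contains $O(n)$ of the $z$. For given $z$ and $b$ the equation
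$\tRe wz=b$ has $O(H)$ solutions with $N(w)\le4M$. We shall use the parameters
$L_1=L^A$, $L_2=L_1^{10}$ and $L_3=\lceil L_2^{10}\rceil$.

\subsection{Coordinates in a sector}
Let $g_k$ be rotation through $-2\pi k/T$, followed by the map
$(s,t)\mapsto(s/\sqrt T,t\sqrt T)$. Then $|g_kz|\ll\sqrt n$ for $z\in S_k$ with
$N(z)\le2N$. Call $k$ regular if $|g_ky|\ge1/L_1$ for all non-zero
$y\in\Z[i]$. If this inequality fails for $y$, then
\[
|y|\le\sqrt T/L_1,\qquad|\sin(\arg y-2\pi k/T)|\le(L_1\sqrt T|y|)^{-1}.
\]
A given $y$ thus accounts for $O(\sqrt T/(L_1|y|))$ values of $k$, and there
are $O(T/L_1^2)$ irregular $k$ in all. They contribute $O(X/L_1^2)$ to
$\cS(\alpha,\beta)$, and we discard them.

For regular $k$, a reduced basis of $g_k\Z[i]$ provides a positively oriented
basis $\omega_1,\omega_2$ of $\Z[i]$ such that
\begin{equation}\label{eq:coord}
y=r\omega_1+s\omega_2\quad\Longrightarrow\quad r,s\ll L_1|g_ky|.
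\end{equation}
After a bounded unimodular substitution we may suppose that
$\omega_1\equiv1\modd2$. We call $(r,s)$ the local coordinates of $y$. For
primary $y$, the coordinate $r$ is odd and $s$ is even.

\subsection{Cauchy's inequality}
If $\tRe wz\ll Y^2$ then
\begin{equation}\label{eq:angle}
\arg w+\arg z\equiv\pi/2+O(1/T)\modd\pi .
\end{equation}
So each $w$ interacts with $O(1)$ sectors. Let $F\ge0$ be a Lipschitz function
supported on $[\frac12,2]$ and equal to $1$ on $[1,\sqrt2]$. The square of the
remaining sum is $O(M\sum_kV_k)$, where
\[
V_k=\sum_wF\bfrac{|w|}{\sqrt M}\Big|\sum_{z\in S_k}\beta(z)\lambda(\tRe wz)\Big|^2
\]
and $w$ now runs over all primitive Gaussian integers. It suffices to show, for
regular $k$, that
\begin{equation}\label{eq:Vk}
V_k\ll nY^2L_1^{-2}+L^CY^2\sigma_k(\beta).
\end{equation}

On expanding the square we obtain $z_1,z_2\in S_k$ with $\tRe wz_j=p_j^2$. Put
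$\Delta=\tIm\bar z_1z_2$, which is also the determinant of the local
coordinates. If $\Delta=0$ then $z_1=z_2$. These terms contribute $O(nHYL)$,
which is $O(nY^2Lx^{-\eta})$.

Suppose that $\Delta\ne0$. Given $z_1$ and $\Delta$, the value of $z_2$ is
determined up to integer multiples of $z_1$. Hence
\begin{equation}\label{eq:pairs}
\Delta\ll n,\text{ and each value of $\Delta$ arises from $O(n)$ pairs.}
\end{equation}
There is a unique reduced class $c$ modulo $\Delta$ with
$z_1\equiv cz_2\modd\Delta$. Since $z_2$ and $(z_1-cz_2)/\Delta$ form a basis
of $\Z[i]$, any two pairs with the same $(\Delta,c)$ are related by a matrix in
$SL_2(\Z)$. Solving for $w$ gives
\[
\bar w=iw^*,\qquad w^*=(p_2^2z_1-p_1^2z_2)/\Delta ,
\]
so that $w$ is integral precisely when
\begin{equation}\label{eq:cong}
p_1^2\equiv cp_2^2\modd\Delta .
\end{equation}
The case $p_1=p_2$ does not occur, since it would make $z_1-z_2$ a non-zero
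multiple of $i\bar w$, which is too long. If $p_1\ne p_2$, then \eqref{eq:cong}
implies that $w$ is primitive and that $(p_1p_2,\Delta)=1$.

\subsection{Small determinants}
The numbers $p_1$, $p_2$ and $\Delta$ determine $c$. Two triples
$(w^*,z_1,z_2)$ with the same $(p_1,p_2,\Delta)$ are therefore related by a
matrix in $SL_2(\Z)$. We have $|w^*|\le2\sqrt M$ and
$|\tIm\bar z_1w^*|=p_1^2$, whence $|g_kw^*|\ll H\sqrt n$. We compute the matrix
in local coordinates from its action on $w^*$ and $z_1$. By \eqref{eq:coord}
its entries are $O(L_1^2Hn/Y^2)=O(L_1^2)$. So there are $O(L_1^8)$ triples for
each $(p_1,p_2,\Delta)$. The terms with $|\Delta|\le2n/L_2$ thus contribute
$O(nY^2L_1^{-2})$ to $V_k$, even in absolute value.

\subsection{Extracting the main term}
Now let $|\Delta|\ge n/L_2$. In the same way, a matrix relating two pairs has
entries $O(L_1^2L_2)$, so that
\begin{equation}\label{eq:multip}
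\text{each $(\Delta,c)$ arises from $O(L_2^5)$ pairs.}
\end{equation}
Also $c\not\equiv1\modd\Delta$, since the local coordinates of $z_1-z_2$ are
$O(L_1\sqrt n)$. In conjunction with \eqref{eq:cong}, the conditions
$p_1\ne p_2$ and $(p_1p_2,\Delta)=1$ are therefore equivalent.

Let $F_1$ be a Lipschitz function with values in $[0,1]$, which is $0$ on
$[0,1]$ and $1$ on $[2,\infty)$. By the previous step we may replace the weight
$F(|w|/\sqrt M)$ by $\Psi|\Delta|/n$, where
\[
\Psi=F\bfrac{|p_2^2z_1-p_1^2z_2|}{|\Delta|\sqrt M}F_1\bfrac{L_2|\Delta|}{n}
\frac n{|\Delta|}\ll L_2 .
\]
Divide the range of each of $\arg z_j$, $|z_j|$ and $p_j$ into $L_3$ equal
parts. On each resulting cell $U_1\times U_2\times J_1\times J_2$, the
determinant varies by $O(n/L_3)$, and $p_2^2z_1-p_1^2z_2$ varies by
$O(Y^2\sqrt N/L_3)=O(n\sqrt M/L_3)$. Hence $\Psi$ varies by $O(L_2^3/L_3)$. We
replace $\Psi$ by its infimum on the cell. By \eqref{eq:multip} the total error
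is $O(nY^2L_2^8/L_3)$, which is acceptable. Thus
\begin{equation}\label{eq:Vk2}
V_k\ll nY^2L_1^{-2}+L_2L_3^6\max\Big|\sum_{z_j\in U_j}\beta(z_1)
\overline{\beta(z_2)}\,\frac{|\Delta|}n\sum_{a^2\equiv c\modd\Delta}
P(|\Delta|,a)\Big|,
\end{equation}
where
\[
P(q,a)=\sum_{\substack{p_j\in J_j,\ (p_1p_2,q)=1\\ p_1\equiv ap_2\modd q}}
\log p_1\log p_2 .
\]
The maximum is over cells on which $|\Delta|\ge n/L_2$ throughout, and by
symmetry we may take $\Delta>0$. The next lemma is Corollary 2 of Heath-Brown
and Li \cite{HBL}, combined with the Prime Number Theorem.

\begin{lem}\label{lem:HBL}
For each $B$ there is a $B'$ such that, for all intervals $J_1,J_2\subseteq J$,
\[
\sum_{q\le Y^2L^{-B'}}\ \sum_{\substack{a\modd q\\(a,q)=1}}
\left|P(q,a)-\frac{|J_1||J_2|}{\phi(q)}\right|^2\ll Y^4L^{-2B}.
\]
\end{lem}

We replace $P(\Delta,a)$ in \eqref{eq:Vk2} by $|J_1||J_2|/\phi(\Delta)$. By
\eqref{eq:multip} and Cauchy's inequality the error in $V_k$ is
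$O(L_2^6L_3^6nY^2L^{-B})$. Let $\varrho(c,q)$ be the number of square roots of
$c$ modulo $q$. Then \eqref{eq:Vk}, and with it \eqref{eq:short}, follows from
the next proposition.

\begin{prop}\label{prop:quad}
Let $k$ be regular, and let $U_1,U_2\subseteq S_k$ be boxes on whose product
$\Delta>0$. For any $B$, and for $Q=L^C$ with $C$ large enough, we have
\[
\M:=\sum_{z_j\in U_j}\beta(z_1)\overline{\beta(z_2)}\,
\frac\Delta{\phi(\Delta)}\varrho(c,\Delta)\ll n^2L^{-B}+L^Cn\,\sigma_k(\beta).
\]
\end{prop}

\section{Proof of Proposition \ref{prop:quad}; preliminary steps}

The division into ranges which follows is that of \cite{FI} and \cite{HBL}.
Write $\Delta=t\Delta'$, with $t$ a power of $2$ and $\Delta'$ odd. Then
\[
\frac\Delta{\phi(\Delta)}\varrho(c,\Delta)=\varrho(c,t)
\sum_{f\mid\Delta}\frac{\mu^2(f)}{\phi(f)}\sum_{d\mid\Delta'}\mu^2(d)\bfrac cd .
\]
By \eqref{eq:pairs}, the terms with $\max(f,t)>E_1$ contribute
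$O(n^2L^2E_1^{-1/2})$. We take $E_1=L^{2B+4}$.

For any $q$, the classes of $z_1$ and $z_2$ modulo $q$ decide whether
$q\mid\Delta$, and if so they determine $c$ modulo $q$. We therefore fix
$f,t\le E_1$, and fix the classes of $z_1$ and $z_2$ modulo $8tf$. Let
$\beta_1$ and $\beta_2$ be the restrictions of $\beta$ and $\bar\beta$ to these
classes and to $U_1$ and $U_2$. It suffices to prove the stated bound, with a
new and arbitrary $B$, for
\[
\M_1=\sum_{z_1,z_2}\beta_1(z_1)\beta_2(z_2)\sum_{d\mid\Delta'}\mu^2(d)\bfrac cd .
\]
We treat separately the ranges $d\le E$, $E<d\le n/E$ and $d>n/E$, where $E$ is
a large power of $L$.

\section{Proof of Proposition \ref{prop:quad}; middle $d$}

Here we use Proposition 14.1 of Friedlander and Iwaniec \cite{FI}, in the form
quoted in \cite{HBL}. The cases in which $D$ or $R$ is less than $1$ are
trivial.

\begin{lem}\label{lem:FI}
Let $D,R\ge\frac12$ and $S\ge1$. Let $\alpha_{u,s}$ be supported on $R<u\le2R$
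and $S<s\le2S$, with $(u,2s)=1$. Then
\[
\sum_{D<d\le2D}\mu^2(2d)\sum_{a\modd d}\Big|\sum_{s\equiv au\modd d}
\alpha_{u,s}\bfrac ud\Big|^2\ll\mathfrak N\sum_{u,s}\tau(u)|\alpha_{u,s}|^2,
\]
where
\[
\mathfrak N=D+D^{-1/2}RS+D^{1/3}(RS)^{2/3}(\log4RS)^4
+(R+S)^{1/12}(RS)^{11/12+\epsilon}.
\]
\end{lem}

We apply this in the local coordinates $(r_j,s_j)$ of $z_j$, which are bounded
by some $Z\asymp L_1\sqrt n$. Both $\Delta$ and $c$ are unaffected by the change
of basis. There are $O(1)$ points with $s_j=0$. They contribute
$O(n^{1+\epsilon})$, and we omit them.

Let $d$ be odd and square-free. If $d\mid\Delta$ then $(r_1,d)=(r_2,d)=g$, say.
Put $d=gd_1$ and $r_j=gu_j$. The condition $d\mid\Delta$ then says that
$s_j\equiv au_j\modd{d_1}$ for $j=1,2$, with a common $a$. Moreover
\[
\bfrac cd=\bfrac{s_1s_2}g\bfrac{u_1u_2}{d_1}.
\]
The range $D<d\le2D$ therefore contributes at most
\[
\sum_{g\text{ odd}}\ \sum_{D/g<d_1\le2D/g}\mu^2(2d_1)\sum_{a\modd{d_1}}\
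\prod_{j=1}^2\Big|\sum_{s\equiv au\modd{d_1}}\beta_j(gu\omega_1+s\omega_2)
\bfrac sg\bfrac u{d_1}\Big|.
\]
Split $u$ and $s$ according to sign and into dyadic ranges. By Cauchy's
inequality and Lemma \ref{lem:FI}, the above is
\[
\ll L^{O(1)}\sum_{g\le2D}\frac{Z^2}g
\big(D+D^{-1/2}Z^2+D^{1/3}Z^{4/3}+Z^{23/12+\epsilon}\big).
\]
The whole middle range thus contributes $O(L^{O(1)}L_1^4n^2E^{-1/3})$, where
the exponent $O(1)$ is absolute. We fix $E$ so that this is $O(n^2L^{-B})$.

\section{Proof of Proposition \ref{prop:quad}; large $d$ and small $d$}

\subsection{Large $d$}
We return to the usual coordinates $z_j=r_j+is_j$. We need a version of
\cite[Lemma 17.1]{FI}, and our calculation follows the one in \cite{HBL}.

\begin{lem}\label{lem:split}
For $z_1,z_2\in S_k$ with $\Delta=t\Delta'>0$ we have
$\bfrac c{\Delta'}=\iota\,[z_1]\overline{[z_2]}$, where $|\iota|=1$ and $\iota$
depends only on $k$, $t$ and the classes of $z_1$ and $z_2$ modulo $8t$.
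\end{lem}

\begin{proof}
The numbers $r_1$ and $r_2$ have the same sign. Changing the signs of both
$z_j$ if necessary, we may suppose that they are positive. Put $g=(r_1,r_2)$,
$r_j=gu_j$ and $\Delta'=g\delta$. Then $t\delta=u_1s_2-u_2s_1$ and
$(\delta,u_1u_2)=1$. Since $s_1\equiv cs_2\modd g$ and
$u_1\equiv cu_2\modd\delta$, we have
\[
\bfrac c{\Delta'}=\bfrac{s_1s_2}g\bfrac{u_1u_2}\delta .
\]
Write $\langle a,b\rangle=(-1)^{(a-1)(b-1)/4}$. By quadratic reciprocity,
\begin{align*}
\bfrac{u_1u_2}\delta
&=\langle\delta,u_1u_2\rangle\bfrac t{u_1u_2}\bfrac{-u_2s_1}{u_1}
\bfrac{u_1s_2}{u_2}\\
&=\langle\delta u_1,u_1u_2\rangle\bfrac t{u_1u_2}\bfrac{s_1}{u_1}
\bfrac{s_2}{u_2}.
\end{align*}
As $g^2\equiv1\modd8$, we obtain
\[
\bfrac c{\Delta'}=\langle\Delta'r_1,r_1r_2\rangle\bfrac t{r_1r_2}
\bfrac{s_1}{r_1}\bfrac{s_2}{r_2},
\]
and the lemma follows.
\end{proof}

For $d>n/E$ write $\Delta'=dm$, so that $m\ll E$. Insert
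$\mu^2(d)=\sum_{l^2\mid d}\mu(l)$. By \eqref{eq:pairs}, the terms with
$l>E_2=L^{B+1}$ contribute $O(n^2L^{-B})$.

For given $m$ and $l$ the condition on $d$ is $\Delta>tmn/E$. Let
$E_3=\lceil EE_2L^B\rceil$, and divide the ranges of $\arg z_j$ and $|z_j|$ into
$E_3$ equal parts. If a pair of the resulting boxes does not decide the
condition, then $\Delta=tmn/E+O(n/E_3)$ on it. By \eqref{eq:pairs} such pairs
contribute $O(EE_2n^2/E_3)=O(n^2L^{-B})$ in all.

On each remaining pair of boxes we fix $z_1$ and $z_2$ modulo $8tfml^2$. This
decides whether $ml^2\mid\Delta'$, and it determines $\bfrac cm$. By Lemma
\ref{lem:split}, the symbol $\bfrac cd=\bfrac cm\bfrac c{\Delta'}$ is then a
constant multiple of $[z_1]\overline{[z_2]}$. The sum over $z_1$ is at most
$\sigma_k(\beta)$, and the sum over $z_2$ is $O(n)$. The number of cases and
the moduli are bounded by a power of $L$, so the total is
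$O(L^Cn\sigma_k(\beta))$.

\subsection{Small $d$}
For $d\le E$ we fix $z_1$ and $z_2$ modulo $8tfd$. This decides whether
$d\mid\Delta$, and it determines $\bfrac cd$. The sums over $z_1$ and $z_2$
again separate, and the total is $O(L^Cn\sigma_k(\beta))$. This proves
Proposition \ref{prop:quad}, and hence \eqref{eq:short}.

\section{Proof of Proposition \ref{prop:bilinear}; the longer variable}
\label{sec:long}

We deduce \eqref{eq:long} from \eqref{eq:short}. Define an $N$-sequence by
\[
\beta'(z)=\frac1{HY}\sum_w\overline{\alpha(w)}\lambda(\pm\tRe wz).
\]
Then $\beta'\ll1$, and Cauchy's inequality gives
$|\cS(\alpha,\beta)|^2\ll X\cS(\alpha,\beta')$. We apply \eqref{eq:short} to
$\cS(\alpha,\beta')$, with $2A$ in place of $A$. After enlarging $C$, it is
enough to show that
\begin{equation}\label{eq:transfer}
\|\beta'\|_Q\ll Q\|\alpha\|_Q+x^{-\eta/200}.
\end{equation}

For each $k$ choose $U$, $q$, $z_0$ and $j$ as in the definition of
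$\sigma_k(\beta')$. We may suppose that $z_0$ is primary and that $U$ lies in
the annulus $N<N(z)\le2N$. We have to estimate
\[
\Sigma_k=\sum_w\alpha(w)\sum_{\substack{z\in U\text{ primitive}\\
z\equiv z_0\modd q}}\overline{[z]}^{\,j}\lambda(\pm\tRe wz).
\]
By \eqref{eq:angle} we may confine $w$ to $O(1)$ sectors $S_{k'}$, and each
$k'$ occurs for $O(1)$ values of $k$. We fix $k'$ and the sign of $\tIm wz$.
The quadrants of $w$, $z$ and $wz$ are then fixed.

By \eqref{eq:imp}, terms with $wz$ imprimitive may be inserted or removed at a
total cost $O(x^{1/2+\epsilon})$. If $wz=\pm p^2+ia$ is primitive, then
\[
\bfrac zw=\bfrac{\pm p^2}{N(w)}=1,\qquad[wz]=i^{(\pm p^2-1)/2}=i^{(\pm1-1)/2}.
\]
Thus \eqref{eq:mult} shows that $\overline{[z]}$ is a constant multiple of
$[w]$. We may therefore replace $\overline{[z]}^{\,j}$ by $[w]^j$, and then
drop the primitivity of $z$.

The inner sum is now of the type in Lemma \ref{lem:level}, which we apply to
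$\pm w$ with $\eta/2$ in place of $\eta$. Indeed $N(w)\le2Xx^{-\eta}$, and the
part of $\pm wU$ in a half-plane is a difference of two convex sets. The
remainders, summed over all $k$, are $O(Xx^{-\eta/200})$. The main term is at
most
\[
\frac1q\sum_b\lambda(b)\int_{|a|\le2\sqrt x}\Big|
\sum_{\substack{w\in S_{k'},\ \pm(b+ia)/w\in U\\ \pm\tRe wz_0\equiv b\modd q}}
\frac{\alpha(w)[w]^j}{N(w)}\Big|\,da .
\]
For fixed $a$ and $b$, the variable $w$ runs over a box and over at most $q^2$
residue classes. By partial summation the main term is
$O(XQ\sigma_{k'}(\alpha)/M)$. Hence
\[
\sum_k|\Sigma_k|\ll X(Q\|\alpha\|_Q+x^{-\eta/200}).
\]
On dividing by $HNY\asymp X$ we obtain \eqref{eq:transfer}. This completes the
proof of Proposition \ref{prop:bilinear}.

\section{Distribution of sequences in narrow sectors}

It remains to prove Proposition \ref{prop:sectors}. We need two lemmas on sums
over primes. In both, $B$ is arbitrary and $P_0/2\le P\le x$.

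\begin{lem}\label{lem:hecke}
Let $q\le L^B$ with $4\mid q$, and let $\chi$ be a character of the group of
reduced primary classes modulo $q$. Let $m\in\Z$ and $|m|,|t|\le x^{12}$, and
suppose that $(\chi,m)\ne(\chi_0,0)$. Then for $I\subseteq(P,2P]$ we have
\[
\sum_{N(\varpi)\in I}\chi(\varpi)e^{im\arg\varpi}N(\varpi)^{it}\ll PL^{-B}.
\]
\end{lem}

\begin{proof}
The function $\chi(z)e^{im\arg z}$ of the primary generator $z$ is a
non-principal Hecke character modulo $q$. By Coleman \cite[Theorem 2]{Col}, its
$L$-function has no zero $s$ with
\[
\tRe s\ge1-\frac{c_0}{\max\{\log q,\ (\log V)^{2/3}(\log\log V)^{1/3}\}},
\qquad V=|m|+|\tIm s|+3,
\]
apart from a possible real zero when the character is real. Here $c_0>0$ is
absolute. By Siegel's theorem for these characters (see \cite{Mit}), such a
zero is at distance $\gg q^{-\epsilon}$ from $1$. So there are no zeros with
$\tRe s\ge1-L^{-0.7}$ and $|\tIm s|\le x^{13}$. Since $\log P\gg L^{3/4}$, the
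usual contour integration gives the result.
\end{proof}

Inert primes contribute $O(\sqrt P)$ to this sum, and may be omitted. The next
lemma rests on an idea which goes back to Linnik \cite{Lin}, namely the use of
a high moment to show that exceptional quadratic characters are rare.

\begin{lem}\label{lem:linnik}
Let $\mathcal P$ be a set of primitive primary primes with norms in $(P,2P]$,
and let $2\le V\le2x$. Then there are $O(Vx^\epsilon)$ Gaussian integers $y$
with $0<|y|\le V$ and
\[
\Big|\sum_{\varpi\in\mathcal P}\bfrac y\varpi\Big|>PL^{-B}.
\]
\end{lem}

\begin{proof}
Let $k$ be the least integer for which $Z=(2P)^k\ge V$. Then $k\ll L^{1/4}$ and
$Z\le4x^2$. Take a Schwartz function $\Phi\ge0$ on $\mathbb C$ which is at least
$1$ on the unit disc, and whose Fourier transform is supported inside that
disc. A product of $2k$ of the characters $\bfrac y\varpi$ is periodic modulo a
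Gaussian integer of absolute value at most $Z$. By Poisson summation, its sum
against $\Phi(y/Z)$ is $Z^2\widehat\Phi(0)$ times its mean value. The mean is
zero unless each prime occurs an even number of times. Hence
\[
\sum_{|y|\le Z}\Big|\sum_{\varpi\in\mathcal P}\bfrac y\varpi\Big|^{2k}
\ll Z^2(2kP)^k .
\]
The inner sum therefore exceeds $\frac12PL^{-B}$ in absolute value for only
$O(Z(16kL^{2B})^k)=O(Zx^\epsilon)$ values of $y$ with $|y|\le Z$.

Each $y$ counted in the lemma produces $\gg Z/V$ such values $yu^2$, with
$0<|u|^2\le Z/V$, since multiplication by $u^2$ changes the sum by $O(L)$. Each
value is produced $O(x^\epsilon)$ times, and the lemma follows.
\end{proof}

We turn to Proposition \ref{prop:sectors}. Elements of $\R$ are coprime to $q$,
so the congruence in $\sigma_k$ can be detected by characters $\chi$ as in
Lemma \ref{lem:hecke}. There are $L^{O(1)}$ pairs $(q,\chi)$. It is therefore
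enough to show, for a single factorable $\gamma$, for fixed $\chi$ and $j$, and
for any $B$, that
\begin{equation}\label{eq:goal}
\sum_k\sup_{U\subseteq S_k}\Big|\sum_{z\in U}\gamma(z)\chi(z)[z]^j
-\delta\frac{|I'|}{2\pi}\sum_{N(z)\in I}\gamma(z)\Big|\ll KL^{-B}.
\end{equation}
Here $U=\{z:\arg z\in I',\ N(z)\in I\}$ with $I\subseteq(K,2K]$. We have put
$\delta=1$ if $\chi=\chi_0$ and $j=0$, and $\delta=0$ otherwise. We may suppose
that $K\ge Tx^{\eta/2}$, since otherwise $\gamma=0$. Below, $B'$ denotes a
constant which may be taken as large as we please.

\subsection{The case $j=0$}
Let $h=T^{-1}L^{-B-1}$, and let $\psi_\vartheta(z)$ be the indicator function of
the sector $\vartheta<\arg z\le\vartheta+h$. Then
$h^{-1}\int_{I'}\psi_\vartheta(z)\,d\vartheta=1_{I'}(\arg z)$, unless $\arg z$
is within $h$ of an end of $I'$. By the spacing of the arguments, these
exceptions contribute $O(LT(hK+1))=O(KL^{-B})$ to \eqref{eq:goal}. It therefore
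suffices to prove that
\[
\int_0^{2\pi}\sup_I\Big|\sum_{N(z)\in I}\gamma(z)\chi(z)
\Big(\psi_\vartheta(z)-\frac{\delta h}{2\pi}\Big)\Big|\,d\vartheta\ll hKL^{-B}.
\]

We insert \eqref{eq:fact}, and drop the primitivity of $\varpi v$ by
\eqref{eq:imp}. We divide into ranges $P<N(\varpi)\le2P$ and $V<N(v)\le2V$,
where $PV\asymp K$ and $V\gg Tx^{\eta/2}$. We then remove the condition
$N(\varpi v)\in I$, and with it the supremum, by Lemma \ref{lem:sep}. This
leaves a sum with coefficients $c_\varpi=\chi(\varpi)N(\varpi)^{it'}$ on an
interval of norms, where $|t'|\le x^{12}$, and with coefficients $|b_v|\le1$ on
primitive $v$.

By Parseval's identity, the mean square of this sum with respect to $\vartheta$
is
\[
\ll\sum_m\min(h,|m|^{-1})^2\Big|\sum_\varpi c_\varpi e^{im\arg\varpi}\Big|^2
\Big|\sum_vb_ve^{im\arg v}\Big|^2,
\]
where $m=0$ is omitted if $\chi=\chi_0$. The terms with $|m|>x^{12}$ are
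negligible, and for the others we use Lemma \ref{lem:hecke}. The arguments of
the $v$ are spaced $\gg1/V$ apart, so the large sieve gives
\[
\sum_{|m|\le m_0}\Big|\sum_vb_ve^{im\arg v}\Big|^2\ll(m_0+V)V .
\]
The mean square is thus $O(P^2L^{-2B'}h^2(h^{-1}+V)V)$. Since $V\ge h^{-1}$
this is $O(h^2K^2L^{-2B'})$, which suffices.

\subsection{The case $j=1$}
Since $[z]=0$ for imprimitive $z$, we may insert \eqref{eq:fact} directly. We
divide into dyadic ranges as before, and take the sum over $\varpi$ outside the
supremum. The box $U/\varpi$ meets at most two sectors. On each of these parts
the sign in \eqref{eq:mult} is constant. So it suffices to bound
\[
\sum_\varpi\sum_k\sup_{U\subseteq S_k}
\Big|\sum_{v\in U}\beta(v)\chi(v)[v]\bfrac v\varpi\Big|.
\]

Number the $v$ in order of increasing argument. Membership of a box then means
that $N(v)$ and the number assigned to $v$ each lie in an interval. Two
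applications of Lemma \ref{lem:sep} remove the supremum, at the cost of a
factor $O(L^2)$. We are left with
\[
\Sigma=\sum_k\sum_\varpi\Big|\sum_{v\in S_k}b_v\bfrac v\varpi\Big|,
\qquad|b_v|\le1 .
\]
By Cauchy's inequality,
\[
\Sigma^2\ll TP\sum_k\sum_{v,v'\in S_k}\Big|\sum_\varpi\bfrac{vv'}\varpi\Big|.
\]
There are $O(V^2/T)$ pairs $(v,v')$ here, and $|vv'|\le2V$. By Lemma
\ref{lem:linnik} and the divisor bound, the inner sum is at most $PL^{-2B'}$
for all but $O(Vx^\epsilon)$ of these pairs. Since $V\gg Tx^{\eta/2}$, we
conclude that
\[
\Sigma^2\ll P^2V^2L^{-2B'}+TP^2Vx^\epsilon\ll K^2L^{-2B'}.
\]
This proves \eqref{eq:goal}. Proposition \ref{prop:sectors} follows, and the
proof of both theorems is complete.

\end{document}
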